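# Approximate diagonalization: the real Davies conjecture, the order √n, and a dimension-free bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an $n\times n$ matrix with $\|A\|\le1$. If $A$ is real, we show that it lies within $\delta$ of a real matrix with eigenvector condition number $O(\sqrt{n\log n}\,\delta^{-1+1/n})$. This proves the real Davies conjecture with no logarithmic loss in the accuracy. For complex matrices we obtain $O(\sqrt n\,\delta^{-1+1/n})$, and we show that the factor $\sqrt n$ is necessary over both fields. We also prove, over both fields, a bound that is polynomial in $1/\delta$ and independent of $n$. This answers a question of Davidson, Herrero and Salinas.

## 1. Introduction

Throughout, $\mathbb F$ is $\mathbb R$ or $\mathbb C$, $n\ge2$, and $\|\cdot\|$ is the operator norm. The letters $c,C$ denote positive absolute constants that may change from line to line. Put $\kappa(S)=\|S\|\|S^{-1}\|$. The *eigenvector condition number* $\kappa_V(M)$ is the infimum of $\kappa(V)$ over complex $V$ with $V^{-1}MV$ diagonal, and is $\infty$ if there is no such $V$. Define
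$$K_{\mathbb F}(n,\delta)=\sup_{A\in\mathbb F^{n\times n},\ \|A\|\le1}\ \ \inf_{E\in\mathbb F^{n\times n},\ \|E\|\le\delta}\kappa_V(A+E).$$

### Previous results

Davies [D] conjectured that there are constants $d_n$ such that
$$\inf_E\big(\varepsilon\,\kappa_V(A+E)+\|E\|\big)\le d_n\sqrt\varepsilon\qquad(\|A\|\le1,\ 0<\varepsilon<1).\tag{1}$$
Banks, Kulkarni, Mukherjee and Srivastava [BKMS] proved this over $\mathbb C$ by showing
$$K_{\mathbb C}(n,\delta)\le4n^{3/2}(1+\delta^{-1}).$$
They also showed that, for fixed $n$ and $\delta\to0$, the Jordan block forces growth of order at least $\delta^{-1+1/n}$.

Over $\mathbb R$, Jain, Sah and Sawhney [JSS] proved
$$K_{\mathbb R}(n,\delta)\le Cn^2\delta^{-1}\sqrt{\log(n/\delta)},$$
which gives (1) up to a factor $(\log(1/\varepsilon))^{1/4}$. Independently, Banks, Garza-Vargas, Kulkarni and Srivastava [BGKS] obtained a bound with dependence $\delta^{-3/2}$.

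Erdős and Ji [EJ] later proved nearly optimal estimates for the norms of the spectral projections $P_j$ under real or complex i.i.d. noise. These norms are typically of order $\sqrt n$, so the usual inequality $\kappa_V\le(n\sum\|P_j\|^2)^{1/2}$ cannot give better than $n^{3/2}$ for such perturbations. Recently Colbrook [C] gave a fast deterministic algorithm that finds a complex perturbation for which $\kappa_V$ divided by the minimum eigenvalue gap is $O((n/\delta)^{20/3})$.

Two questions are recorded in [BKMS, §5]. The first asks for the order of growth of $\sup_{0<\delta<1}\delta K_{\mathbb C}(n,\delta)$, which was known only to lie between $1$ and $8n^{3/2}$. The second, due to Davidson, Herrero and Salinas [DHS], asks whether $K_{\mathbb C}(n,\delta)$ is bounded in $n$ for fixed $\delta$.

### New results

**Theorem 1.** For $0<\delta\le1$,
$$K_{\mathbb R}(n,\delta)\le300\sqrt{n\log(en)}\;\delta^{-1+1/n},\qquad K_{\mathbb C}(n,\delta)\le32\sqrt n\;\delta^{-1+1/n}.$$

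**Theorem 2.** There is an absolute constant $C$ such that $K_{\mathbb F}(n,\delta)\le(2/\delta)^C$ for both fields, all $n$ and all $0<\delta\le1$.

**Theorem 3.** If $2^{-n}\le\delta\le1/2$, there is a real $n\times n$ matrix $A$ with $\|A\|\le1$ such that every complex $E$ with $\|E\|\le\delta$ satisfies
$$\kappa_V(A+E)\ge\frac c\delta\min\Big\{\sqrt n,\ \frac1{\delta\log(1/\delta)}\Big\}.$$

In particular,
$$K_{\mathbb C}(n,\delta)\asymp\frac{\sqrt n}\delta\qquad\text{for}\quad 2^{-n}\le\delta\le\frac1{\sqrt n\log(en)}.$$
So the answer to the first question is $\sqrt n$, and the answer to the second is yes. The exponent of $\delta$ in Theorem 1 is optimal for every $n$, by the Jordan block example.

**Corollary 4.** Davies' conjecture (1) holds for real $A$ and real $E$, with $d_n\le C(n\log n)^{1/4}$. Over $\mathbb C$, the best constant in (1) has order exactly $n^{1/4}$.

*Proof.* For the upper bounds, use Theorem 1 with $\delta=(n\log(en))^{1/4}\sqrt\varepsilon$ or $\delta=n^{1/4}\sqrt\varepsilon$ respectively. If this $\delta$ exceeds $1$, take $E=-A$. For the lower bound, use Theorem 3 with $\delta=2^{-n}$ and $\varepsilon=\delta^2/\sqrt n$. Every $E$ then has $\|E\|>\delta$ or $\varepsilon\kappa_V(A+E)\ge c\delta$. ∎

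Two gaps remain. The real upper and lower bounds differ by $\sqrt{\log n}$ in the range above. The exponent in Theorem 2 is large, whereas Theorem 3 shows only that it must be at least $2$. Our theorems assert the existence of a perturbation and make no claim about i.i.d. noise.

### Method

We choose $A+E$ to maximize a logarithmic potential minus a multiple of the squared Frobenius norm $\|E\|_F^2$. Colbrook [C] uses the logarithm of the discriminant with such a penalty, applying Jensen's formula and a count of eigenvalue collisions along rank-one lines. Those ingredients appear here too.

Our potential also contains an area average of $\log|\det(z-M)|$. At a global maximizer we obtain dimension-free estimates for all the scalar resolvents $v^*(z-M)^{-1}u$ at once. Over $\mathbb R$, Poisson's formula replaces Jensen's. A minimax lemma then converts the scalar estimates into a bound on $\kappa_V$ with only a constant loss.

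## 2. A scalar description of $\kappa_V$

For $M$ with simple spectrum and spectral projections $P_1,\dots,P_n$, put
$$\beta_{\mathbb F}(M)=\sup\Big\{\sum_j|v^*P_ju|:\ u,v\in\mathbb F^n,\ \|u\|=\|v\|=1\Big\}.$$

**Lemma 5.**

(a) If $Q_1,\dots,Q_r$ are Riesz projections of a matrix $M$ for disjoint sets of eigenvalues, then $\sum_j|v^*Q_ju|\le\kappa_V(M)$ for all unit vectors $u,v$.

(b) If $M$ has simple spectrum, then $\kappa_V(M)\le\frac4\pi\beta_{\mathbb C}(M)\le\frac8\pi\beta_{\mathbb R}(M)$.

*Proof.* (a) If $V$ diagonalizes $M$, the sum is at most $\sum_k|(V^*v)_k|\,|(V^{-1}u)_k|\le\kappa(V)$.

(b) Write $P_j=x_jy_j^*$. For $s\in\mathbb R^n$ let $V_s$ have columns $e^{s_j/2}x_j$, so that $V_s^{-1}$ has rows $e^{-s_j/2}y_j^*$. Then
$$2\kappa_V(M)\le\|V_s\|^2+\|V_s^{-1}\|^2=\max_{\rho,\sigma}\sum_j\big(e^{s_j}x_j^*\rho x_j+e^{-s_j}y_j^*\sigma y_j\big),$$
where $\rho,\sigma$ range over positive semidefinite matrices of trace one. The last sum is convex in $s$, and affine in $(\rho,\sigma)$ on a compact convex set. Minimizing over $s$ and using the minimax theorem gives
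$$\kappa_V(M)\le\sup_{\rho,\sigma}\sum_j(x_j^*\rho x_j)^{1/2}(y_j^*\sigma y_j)^{1/2}.$$
Let $v,u$ be independent centered complex Gaussian vectors with covariances $\rho,\sigma$. The sum on the right equals
$$\frac4\pi\,\mathbb E\sum_j|v^*P_ju|\le\frac4\pi\beta_{\mathbb C}(M)\,\mathbb E\|u\|\|v\|\le\frac4\pi\beta_{\mathbb C}(M).$$
Splitting vectors into real and imaginary parts gives $\beta_{\mathbb C}\le2\beta_{\mathbb R}$. ∎

## 3. The extremal perturbation

Fix a nonempty bounded open set $\Omega\subset\mathbb C$, of area $|\Omega|$, and let $\mu$ be normalized area measure on $\Omega$. Write $\operatorname{disc}M=\prod_{j<k}(\lambda_j-\lambda_k)^2$, where the $\lambda_j$ are the eigenvalues of $M$.

Suppose $M$ has simple spectrum, and let $u,v$ be vectors. Put
$$f(z)=f_{u,v}(z)=v^*(z-M)^{-1}u=\sum_j\frac{a_j}{z-\lambda_j},\qquad a_j=v^*P_ju.$$
Then
$$\det(z-M-tuv^*)=\det(z-M)\,(1-tf(z)).\tag{2}$$
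The coefficients of this polynomial are affine in $t$, so its discriminant has degree at most $2n-2$ in $t$. Hence, for some $w_l\in\mathbb C$,
$$\operatorname{disc}(M+tuv^*)=\operatorname{disc}(M)\prod_{l=1}^{2n-2}(1-tw_l).\tag{3}$$
Define
$$\nu=\nu_{u,v}=f_*\mu+\frac1{2n}\sum_l\delta_{w_l},$$
where $f_*\mu$ is the image measure and $\delta_w$ is a unit point mass. The mass of $\nu$ is at most $2$. Also $\int|w|\,d\nu<\infty$, since the poles of $f$ are simple.

**Proposition 6.** Let $A\in\mathbb F^{n\times n}$ and $\eta>0$. There is $M\in\mathbb F^{n\times n}$ with simple spectrum and $\|M-A\|<2\eta$ such that the following holds for all unit $u,v\in\mathbb F^n$ and all $L>0$.

If $\mathbb F=\mathbb C$, then
$$\nu\{|w|\ge L\}\le\frac{e^2}{\eta^2L^2}.\tag{4}$$

If $\mathbb F=\mathbb R$, then
$$\nu\{|w|\ge L\}\le\frac{11}{\eta L}\qquad\text{and}\qquad\int|\operatorname{Im}w|\,d\nu\le\frac7{2\eta}.\tag{5}$$

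The proof uses the Bernstein–Walsh inequality in the following form. Suppose $g$ is subharmonic on $\mathbb C$, $g(t)\le m\log(1+|t|)+O(1)$, and $g\le b$ on a real interval $[t_0-r,t_0+r]$. Then, for real $t$ with $x=|t-t_0|/r\ge1$,
$$g(t)\le b+m\log\big(x+\sqrt{x^2-1}\big).\tag{6}$$
This is the maximum principle applied to $g$ minus $m$ times the Green function of the complement of the interval; see [R].

*Proof.* Put
$$\Psi(M)=\int\log|\det(z-M)|\,d\mu(z)+\frac1{2n}\log|\operatorname{disc}M|.$$
This function is upper semicontinuous and grows at most logarithmically. It is finite exactly on the matrices with simple spectrum. Therefore
$$\Psi(M)-\eta^{-2}\|M-A\|_F^2$$
attains its maximum over $\mathbb F^{n\times n}$ at a matrix $M=A+E$ with simple spectrum.

Fix unit $u,v\in\mathbb F^n$. By (2) and (3),
$$g(t):=\Psi(M+tuv^*)-\Psi(M)=\int\log|1-tw|\,d\nu(w)\qquad(t\in\mathbb C).$$
Thus $g$ is subharmonic, $g(0)=0$, and $g(t)\le2\log(1+|t|)+O(1)$. Maximality gives
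$$g(t)\le\eta^{-2}\big(2\operatorname{Re}(\bar t\,u^*Ev)+|t|^2\big)\qquad(t\in\mathbb F).\tag{7}$$

*The size of $E$.* Suppose $\sigma=\|E\|>0$, and choose $u,v$ with $u^*Ev=-\sigma$. By (7), $g\le-3\sigma^2/(4\eta^2)$ on $[\sigma/2,3\sigma/2]$. Now (6) at $t=0$ gives
$$\frac{3\sigma^2}{4\eta^2}\le2\log(2+\sqrt3)<3.$$
Hence $\sigma<2\eta$. From now on $u,v$ are again arbitrary unit vectors in $\mathbb F^n$.

*The complex case.* Average (7) over $|t|=\tau$. Jensen's formula gives $\int\log^+(\tau|w|)\,d\nu\le\tau^2/\eta^2$. Taking $\tau=e/L$ proves (4).

*The real case.* Put $h(t)=g(t)+g(-t)$. By (7), $h(t)\le2t^2/\eta^2$ on $\mathbb R$. By (6) with $m=4$ and the interval $[-\eta,\eta]$, we also have $h(t)\le2+4\log(2t/\eta)$ for $t\ge\eta$. Consequently
$$\int_0^\infty\frac{\max(h(t),0)}{t^2}\,dt\le\frac{8+4\log2}\eta.$$
For $s>0$, Poisson's formula in an open half-plane where $1-tw$ has no zero gives
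$$\frac1\pi\int_{\mathbb R}\frac{s\,\log|1-tw|}{s^2+t^2}\,dt=\frac12\log\big(1+2s|\operatorname{Im}w|+s^2|w|^2\big).$$
We may integrate this against $\nu$ and exchange the integrals, because $\log^+|1-tw|\le\log(1+|t|)+\log(1+|w|)$. We obtain
$$\int\log\big(1+2s|\operatorname{Im}w|+s^2|w|^2\big)\,d\nu=\frac2\pi\int_0^\infty\frac{s\,h(t)}{s^2+t^2}\,dt\le\frac{7s}\eta.$$
Taking $s=1/L$ gives the first bound in (5), since $7/\log2<11$. Dividing by $s$ and letting $s\downarrow0$ gives the second, by Fatou's lemma. ∎

## 4. Proof of Theorem 1

Let $\|A\|\le1$. Apply Proposition 6 with $\eta=\delta/3$ and with the pseudospectrum
$$\Omega=\{z:\sigma_{\min}(z-A)<\delta\}.$$
It contains the eigenvalues of every complex matrix at distance less than $\delta$ from $A$.

On $\Omega$ we have $|z|<2$, and so $|\det(z-A)|\le3^{n-1}\delta$. Pólya's inequality [P] states that $\{|p|\le R^n\}$ has area at most $\pi R^2$ when $p$ is monic of degree $n$. Hence
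$$\Theta:=\frac1\eta\sqrt{\frac{|\Omega|}\pi}\le9\,\delta^{-1+1/n}.\tag{8}$$
Fix unit vectors $u,v\in\mathbb F^n$. By Lemma 5 it suffices to bound $\sum_j|a_j|$.

### The complex case

All the $\lambda_j$ lie in the open set $\Omega$. The behavior of $f$ at its poles gives
$$\lim_{L\to\infty}L^2\mu\{|f|\ge L\}=\frac\pi{|\Omega|}\sum_j|a_j|^2.$$
(This is a scalar version of the limiting area formula used in [BKMS].) By (4), $\sum|a_j|^2\le e^2\Theta^2$, so $\sum|a_j|\le e\sqrt n\,\Theta$. Lemma 5 and (8) give
$$\kappa_V(M)\le\frac{36e}\pi\sqrt n\,\delta^{-1+1/n}\le32\sqrt n\,\delta^{-1+1/n}.$$

### The real case

For small complex $t$, let $\phi_j(t)$ be the eigenvalue of $M+tuv^*$ near $\lambda_j$. It is holomorphic, and $\phi_j'(0)=a_j$. Let $r_j\in(0,\eta]$ be the largest radius, capped at $\eta$, such that $\phi_j$ extends holomorphically to $D_j=\{|t|<r_j\}$.

For $t\in D_j$, the value $\phi_j(t)$ is still an eigenvalue of $M+tuv^*$. Since $\|M+tuv^*-A\|<3\eta=\delta$, we have $\phi_j(D_j)\subset\Omega$.

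**Claim 1.** $\displaystyle\sum_j r_j^{-1}\le44\,n\log(en)/\eta$.

If $r_j<\eta$, choose a point $t_j$ with $|t_j|=r_j$ across which $\phi_j$ does not extend. Fix one such point $t_0$. Near $t_0$, the roots of (2) split into Puiseux cycles. The functions $\phi_j$ with $t_j=t_0$ are distinct root branches on the part of $\{|t|<|t_0|\}$ near $t_0$. Each belongs to a cycle of length at least $2$, since a cycle of length $1$ is holomorphic at $t_0$.

Within a cycle of length $k\ge2$, differences of roots are $O(|t-t_0|^{1/k})$. The cycle therefore contributes at least $k-1\ge k/2$ to the order of vanishing of the discriminant at $t_0$. So the number of $j$ with $t_j=t_0$ is at most twice that order. By (3) and (5), for $r<\eta$,
$$\#\{j:r_j\le r\}\le2\,\#\{l:|w_l|\ge1/r\}\le44\,nr/\eta.$$
The outer inequality is trivial for $r=\eta$. Thus the $k$-th smallest of the $r_j$ is at least $k\eta/(44n)$, and Claim 1 follows.

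**Claim 2.** $\displaystyle\sum_jr_j|a_j|^2\le\frac{7|\Omega|}{2\pi\eta}$.

Consider only indices with $a_j\ne0$, and put $F=1/f$. Each such $\phi_j$ is nonconstant, so (2) gives $F(\phi_j(t))=t$ throughout $D_j$. Hence $\phi_j$ is injective and $F'\ne0$ on its image.

The images are pairwise disjoint. Indeed, $\phi_j(t)=\phi_k(t')$ forces $t=t'$. Local invertibility of $F$ then gives $\phi_j=\phi_k$ near $t$, and hence on $D_j\cap D_k$. Evaluating at $0$ gives $j=k$.

Changing variables on each image, we find
$$\int_\Omega|\operatorname{Im}f|\,d^2z\ \ge\ \sum_j\int_{D_j}\Big|\operatorname{Im}\frac1t\Big|\,|\phi_j'(t)|^2\,d^2t=\sum_j\int_0^{r_j}\!\!\int_0^{2\pi}|\sin\theta|\,|\phi_j'(re^{i\theta})|^2\,d\theta\,dr.$$
The mean of $\log|\sin\theta|$ is $-\log2$. The mean of $\log|\phi_j'(re^{i\theta})|$ is at least $\log|a_j|$. By the arithmetic–geometric mean inequality, the inner integral is at least $\pi|a_j|^2$. By (5), the left side is at most $7|\Omega|/(2\eta)$. This proves Claim 2.

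Cauchy–Schwarz and the two claims give
$$\sum_j|a_j|\le\sqrt{154\,n\log(en)}\;\Theta.$$
Since $\frac8\pi\cdot9\sqrt{154}<300$, Lemma 5 and (8) complete the proof. ∎

## 5. Proof of Theorem 2

We cut the plane into vertical strips of width $\delta$ and color them periodically with a bounded number of colors. Within each color, a flow moves the spectrum onto the center lines of the strips. All the steps can be carried out over $\mathbb F$. Write $\operatorname{He}B=(B+B^*)/2$.

### Two lemmas

The first lemma is the Fourier method of Bhatia, Davis and McIntosh [BDM].

**Lemma 7.** There is an absolute constant $c_0\ge1$ with the following property. Let $N$ be normal, with eigenvalues $\lambda_p$, and let $\gamma>0$. Suppose that, in an orthonormal eigenbasis of $N$, we have $Y_{pq}=0$ whenever $|\lambda_p-\lambda_q|<\gamma$. Then
$$\|Y\|\le c_0\gamma^{-1}\|NY-YN\|.$$

*Proof.* By scaling, assume $\gamma=1$. Choose $\psi\in C_c^\infty(\mathbb R^2\setminus\{0\})$ with $\sum_{l\ge0}\psi(2^{-l}\xi)=1$ for $|\xi|\ge1$. The inverse Fourier transform of $\psi(2^{-l}\xi)/(\xi_1+i\xi_2)$ has $L^1$ norm $C2^{-l}$. Summing over $l$ gives $k\in L^1(\mathbb R^2)$ with
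$$\int k(s)e^{-is\cdot\xi}\,ds=\frac1{\xi_1+i\xi_2}\qquad(|\xi|\ge1).$$
Let $U_s$ be the diagonal unitary with entries $\exp(i(s_1\operatorname{Re}\lambda_p+s_2\operatorname{Im}\lambda_p))$. Comparing entries gives $Y=\int k(s)\,U_s^*(NY-YN)U_s\,ds$. ∎

The second lemma lets us change the Hermitian part in a badly conditioned basis without enlarging the perturbation in the original basis.

**Lemma 8.** Let $S$ be invertible and $W$ Hermitian. There is a unique Hermitian $Z$ with $\operatorname{He}(S^{-1}ZS)=W$. It depends smoothly on $S$, is real if $S$ and $W$ are real, and satisfies
$$\|Z\|\le\|W\|,\qquad\|S^{-1}ZS\|\le(1+\log\kappa(S))\,\|W\|.$$

*Proof.* By the singular value decomposition, it suffices to prove existence, uniqueness and the bounds for $S=\operatorname{diag}(e^{x_p})$. The unique solution is then given by
$$Z_{pq}=\frac{W_{pq}}{\cosh(x_p-x_q)},\qquad(S^{-1}ZS)_{pq}=\big(1-\tanh(x_p-x_q)\big)W_{pq}.$$

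It is classical that $1/\cosh x$ and $(\tanh x)/x$ are characteristic functions of probability measures. Indeed, their product expansions have factors $(1+ax^2)/(1+bx^2)$ with $0\le a<b$, and each factor corresponds to a mixture of a point mass and a Laplace distribution. For a characteristic function $\varphi$, entrywise multiplication by $\varphi(x_p-x_q)$ is an average of unitary conjugations, and so is a contraction. This gives the first bound.

For the second, note that the matrix with entries $(x_p-x_q)W_{pq}$ is the commutator of $\operatorname{diag}(x_p)$ with $W$. Its norm is at most $(\max x_p-\min x_p)\|W\|=\log\kappa(S)\,\|W\|$. Now apply the multiplier $(\tanh x)/x$.

Smoothness and reality follow from the unique solvability of the linear equation. ∎

### Step 1: a smooth functional calculus

Let $\|A\|\le1$. Apply Proposition 6 with $\eta=\delta/2$ and $\Omega=\{|z|<3\}$. Then $\|M-A\|\le\delta$ and $\|M\|\le2$. We claim that
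$$\int_\Omega|\operatorname{Im}z|\,|f_{u,v}(z)|\,d^2z\le C\delta^{-1}\|u\|\|v\|\qquad(u,v\in\mathbb C^n).\tag{9}$$

For $\mathbb F=\mathbb C$, integrating the tail bound (4) gives $\int|f|\,d\mu\le2e/\eta$ for unit vectors, and (9) follows.

For $\mathbb F=\mathbb R$ it suffices to treat real $u,v$. Then $f_{Mu,v}=zf_{u,v}-v^*u$, and $v^*u$ is real. So on $\Omega$,
$$|\operatorname{Im}z|\,|f_{u,v}|\le|\operatorname{Im}f_{Mu,v}|+6|\operatorname{Im}f_{u,v}|.$$
Now (9) follows from (5).

For $G\in C^1(\overline\Omega)$ put $G(M)=\sum_jG(\lambda_j)P_j$. The Cauchy–Pompeiu formula gives
$$G(M)=\frac1{2\pi i}\oint_{|z|=3}G(z)(z-M)^{-1}dz-\frac1\pi\int_\Omega\bar\partial G(z)\,(z-M)^{-1}d^2z.$$
By (9), if $|\bar\partial G|\le b\,|\operatorname{Im}z|$ on $\Omega$, then
$$\|G(M)\|\le3\sup|G|+Cb/\delta.\tag{10}$$

### Step 2: coloring the strips

Fix the absolute constant $m=\lceil5c_0\rceil$. Give the strip
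$$\Sigma_j=\{z:(j-\tfrac12)\delta\le\operatorname{Re}z<(j+\tfrac12)\delta\}$$
the color $j\bmod m$. The strips are invariant under complex conjugation. So a unitary change of basis over $\mathbb F$ makes $M$ block upper triangular, with one diagonal block for each color that occurs in its spectrum.

Fix one of these diagonal blocks, $T$. By polynomial interpolation, $G(T)$ is a diagonal block of $G(M)$, so it also satisfies (10). In Steps 2–4, $j$ ranges over the at most $C/\delta$ indices for which $\Sigma_j$ meets the spectrum of $T$. Let $Q_j$ be the spectral projection of $T$ for $\Sigma_j$, and put
$$U_j(t)=e^{t(T-j\delta)}Q_j\qquad(t\in\mathbb R).$$
These matrices have entries in $\mathbb F$.

Choose a smooth $\chi:\mathbb R\to[0,1]$ that equals $1$ for $|x-j\delta|\le\delta/2$ and vanishes for $|x-j\delta|\ge\delta$, with $|\chi'|\le C/\delta$ and $|\chi''|\le C/\delta^2$. Use the standard almost analytic extension
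$$G(z)=e^{t(z-j\delta)}\big(\chi(x)+iy\chi'(x)\big),\qquad z=x+iy.$$
Then $\bar\partial G=\frac i2y\chi''(x)e^{t(z-j\delta)}$. Since $G$ vanishes on the other strips of the same color, $G(T)=U_j(t)$. By (10),
$$\|U_j(t)\|\le C\delta^{-3}e^{\delta|t|}.\tag{11}$$

### Step 3: a new inner product

In the manner of Sz.-Nagy's averaging argument, define
$$H=\sum_j\int_{\mathbb R}e^{-4\delta|t|}\,U_j(t)^*U_j(t)\,dt.$$
By (11), $\|H\|\le C\delta^{-8}$. Since $\|T-j\delta\|\le5$, the range $|t|\le1$ gives
$$x^*Hx\ge c\sum_j\|Q_jx\|^2\ge c\delta\|x\|^2.$$
Hence $S_0=H^{-1/2}$ satisfies $\kappa(S_0)\le C\delta^{-9/2}$.

The ranges of the $Q_j$ are mutually orthogonal for the inner product defined by $H$. For $x$ in the range of $Q_j$, integration by parts gives
$$\big|2\operatorname{Re}x^*H(T-j\delta)x\big|=\Big|\int e^{-4\delta|t|}\frac d{dt}\|U_j(t)x\|^2\,dt\Big|\le4\delta\,x^*Hx.$$
Therefore $B_0=S_0^{-1}TS_0$ is block diagonal for the orthogonal decomposition into the spaces $\mathcal H_j=H^{1/2}\operatorname{ran}Q_j$, and
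$$\operatorname{He}B_0=X+W,\qquad X=\bigoplus_jj\delta\,I_{\mathcal H_j},\qquad\|W\|\le2\delta.$$
Here $W$ is also block diagonal.

### Step 4: removing $W$

Let $\mathcal D$ take the block diagonal part of a matrix for this fixed decomposition. Call $Y$ *off-diagonal* if $\mathcal DY=0$.

For invertible $S$, let $Z(S)$ be the matrix given by Lemma 8 for $-W$, and put $F(S)=S^{-1}Z(S)S$. Consider the system
$$\dot B=\mathcal DF(S),\qquad\dot S=SY,\qquad(B(0),S(0))=(B_0,S_0),\tag{12}$$
where $Y$ is the off-diagonal solution of
$$YB-BY=F(S)-\mathcal DF(S).$$
This is a smooth differential equation for matrices over $\mathbb F$. It is defined on the open set of pairs $(B,S)$, with $B$ block diagonal, for which $S$ is invertible and $Y\mapsto YB-BY$ is invertible on off-diagonal matrices.

Suppose $B$ is block diagonal and $\operatorname{He}B=X+(1-s)W$ with $0\le s\le1$. Then
$$N=B-(1-s)W=X+\tfrac12(B-B^*)$$
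is normal, because $X$ is scalar on each block. Eigenvalues of $N$ in different blocks are at least $m\delta$ apart. By Lemma 7, every off-diagonal $Y$ satisfies
$$\|YB-BY\|\ge(m/c_0-4)\,\delta\|Y\|\ge\delta\|Y\|.\tag{13}$$

In particular, (12) has a local solution. Along it $\operatorname{He}\dot B=-W$, so $\operatorname{He}B(s)=X+(1-s)W$. Thus (13) holds for as long as the solution exists in $[0,1]$. With Lemma 8 it gives
$$\|Y\|\le2\|F(S)\|/\delta\le4(1+\log\kappa(S)).$$
Also, $\dot S=SY$ implies $\log\kappa(S(s))\le\log\kappa(S_0)+2\int_0^s\|Y\|$. By Gronwall's inequality,
$$1+\log\kappa(S(s))\le e^8\big(1+\log\kappa(S_0)\big).\tag{14}$$
So $Y$, $S$, $S^{-1}$ and $B$ stay bounded. Together with (13), this shows that the solution exists on all of $[0,1]$.

Finally,
$$\frac d{ds}(SBS^{-1})=S(YB-BY+\dot B)S^{-1}=Z(S),\qquad\|Z(S)\|\le2\delta.$$
Put $T'=S(1)B(1)S(1)^{-1}$. The matrix $B(1)$ is normal, with Hermitian part $X$. By (14),
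$$\|T'-T\|\le2\delta,\qquad\kappa_V(T')\le(2/\delta)^C.$$
The spectrum of $T'$ lies on the center lines $\operatorname{Re}z=j\delta$ of the strips of its color.

### Step 5: joining the colors

Replace each diagonal block $T$ of $M$ by $T'$. The result $M'$ has entries in $\mathbb F$, and it satisfies $\|M'-A\|\le3\delta$ and $\|M'\|\le4$. The spectra of different diagonal blocks are at least $\delta$ apart.

Suppose that $T_1,T_2$ have spectra at least $\delta$ apart, that $\kappa_V(T_1),\kappa_V(T_2)<K$, and that $\|R\|\le4$. We claim that
$$\kappa_V\begin{pmatrix}T_1&R\\0&T_2\end{pmatrix}\le K(1+4c_0K/\delta)^2.\tag{15}$$
Choose $V_k$ with $D_k=V_k^{-1}T_kV_k$ diagonal and $\|V_k\|=\|V_k^{-1}\|\le\sqrt K$. By Lemma 7, the solution of $YD_2-D_1Y=V_1^{-1}RV_2$ has norm at most $4c_0K/\delta$. The matrix $(V_1\oplus V_2)\begin{pmatrix}I&Y\\0&I\end{pmatrix}$ diagonalizes the matrix in (15), which proves the claim.

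Applying (15) at most $m-1$ times gives $\kappa_V(M')\le(2/\delta)^C$, with a larger absolute constant $C$. Replacing $\delta$ by $\delta/3$ proves Theorem 2. ∎

## 6. Proof of Theorem 3

The example places a diagonal matrix with a lattice spectrum between two weighted cyclic shifts. The shifts amplify the residues at the lattice points. Alternating signs keep the resolvent small enough for these residues to survive a perturbation.

### The construction

Let $\ell\ge2$ be even, let $m\ge2$, and let $\tau>0$ satisfy
$$\tau\ge2\cdot32^{-m},\qquad\tau^{-2}\ge\ell^2\log\ell.\tag{16}$$
In particular $\tau<1$. Put $h=1/(64\ell)$ and
$$\lambda_{pq}=h\Big(p+iq-\frac{\ell+1}2(1+i)\Big),\qquad1\le p,q\le\ell.$$
Let $\Gamma_{pq}$ be the circle of radius $h/3$ about $\lambda_{pq}$. The union $\Gamma$ of these circles lies in $\{|z|\le1/32\}$ and is invariant under conjugation.

Let $D=\operatorname{diag}(\lambda_{pq})$. Define unit vectors $a,b\in\mathbb R^{\ell^2}$ by $a_{pq}=1/\ell$ and $b_{pq}=(-1)^{p+q}/\ell$. For $z\in\Gamma$, the resolvent $R_D=(z-D)^{-1}$ satisfies
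$$\|R_D\|\le C\ell,\qquad\|R_Da\|=\|b^*R_D\|\le C\sqrt{\log\ell},\qquad|b^*R_Da|\le C/\ell.\tag{17}$$
The first bound is immediate. The second follows from $\sum|z-\lambda_{pq}|^{-2}\le Ch^{-2}\log\ell$.

For the third, partition the lattice into $2\times2$ squares. If a square is at distance $d\ge h$ from $z$, the alternating sum of $1/(z-\lambda_{pq})$ over its corners is a mixed second difference, of modulus at most $2h^2/d^3$. These terms sum to $O(1/h)$. The boundedly many remaining squares also contribute $O(1/h)$. Multiplying by $\ell^{-2}$ gives the bound.

Let $B$ be the $m\times m$ matrix with $Be_{j+1}=e_j$ for $j<m$ and $Be_1=\tau e_m$. Since $B^m=\tau I$,
$$R_B:=(z-B)^{-1}=(z^m-\tau)^{-1}\sum_{j=0}^{m-1}z^jB^{m-1-j}.$$
For $|z|\le1/32$, it follows from (16) that
$$\frac\tau2\le|z^m-\tau|\le\frac{3\tau}2,\qquad\|R_B\|\le\frac3\tau,\qquad e_1^*R_Be_m=\frac1{z^m-\tau}.\tag{18}$$

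Define
$$A_0=\begin{pmatrix}B&e_mb^*&0\\0&D&ae_1^*\\0&0&B\end{pmatrix}.$$
Then $\|A_0\|\le2$, and
$$(z-A_0)^{-1}=\begin{pmatrix}R_B&R_Be_mb^*R_D&(b^*R_Da)\,R_Be_me_1^*R_B\\0&R_D&R_Dae_1^*R_B\\0&0&R_B\end{pmatrix}.$$
Assume $2(\ell^2+2m)\le n$, and let $A_1=A_0\oplus\overline{A_0}\oplus I$ have size $n$. This matrix is unitarily similar to a real matrix. By (16)–(18) and the symmetry of $\Gamma$, there is an absolute constant $C_1\ge1$ such that
$$\|(z-A_1)^{-1}\|\le\frac{C_1}{\ell\tau^2}\qquad(z\in\Gamma).\tag{19}$$

Take $u=(0,0,e_m)$ and $v=(e_1,0,0)$ in the summand on which $A_0$ acts. Then
$$v^*(z-A_1)^{-1}u=\frac{b^*R_Da}{(z^m-\tau)^2}.$$
Let $Q_{pq}$ be the Riesz projection of $A_1$ for $\Gamma_{pq}$. Taking residues gives
$$\sum_{p,q}|v^*Q_{pq}u|=\sum_{p,q}\frac1{\ell^2|\lambda_{pq}^m-\tau|^2}\ge\frac4{9\tau^2}.\tag{20}$$

### Stability under perturbation

Put $c_1=1/(4C_1^2)$ and choose $\tau$ by $\tau^{-2}=c_1\ell/\delta$. We verify (16) below. Let $\|E\|\le2\delta$. By (19), $\|E\|\,\|(z-A_1)^{-1}\|\le1/2$ on $\Gamma$. The Neumann series gives
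$$\|(z-A_1-E)^{-1}-(z-A_1)^{-1}\|\le4\delta\Big(\frac{C_1}{\ell\tau^2}\Big)^2=\frac1{\ell\tau^2}\qquad(z\in\Gamma).$$
The total length of $\Gamma$ is $2\pi\ell/192$. Hence the Riesz projections $Q'_{pq}$ of $A_1+E$ for the same circles satisfy
$$\sum_{p,q}\|Q'_{pq}-Q_{pq}\|\le\frac1{192\,\tau^2}.$$
By (20) and Lemma 5(a),
$$\kappa_V(A_1+E)\ge\frac1{3\tau^2}=\frac{c_1\ell}{3\delta}.\tag{21}$$

### The parameters

Since $\kappa_V\ge1$, we may assume that $\delta$ is below a small absolute constant. Then $n$ is large, because $\delta\ge2^{-n}$. Take $m=\lfloor n/8\rfloor$, and let $\ell$ be the largest even integer not exceeding
$$\min\Big\{\frac{\sqrt n}2,\ \frac{c_1}{\delta\log(1/\delta)}\Big\}.$$
Then $\ell\ge2$, $\ell$ is at least half of this minimum, and $2(\ell^2+2m)\le n$.

Since $\ell\le1/\delta$, we have $\ell\log\ell\le c_1/\delta$. This is the second condition in (16). The first holds because, for large $n$,
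$$\tau^2\ge\delta/\ell\ge2^{-n}/\sqrt n\ge4\cdot2^{-10m}.$$

Let $A$ be a real matrix unitarily similar to $A_1/2$. Since $\kappa_V$ is invariant under scaling and unitary similarity, (21) proves Theorem 3. ∎
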